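\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{Poincar\'e--Einstein metrics in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete Riemannian Einstein metrics that are modelled on the irreducible rank two symmetric spaces $\mathbf{SL}(3,\R)/\mathbf{SO}(3)$, $\mathbf{Sp}(4,\R)/\mathbf U(2)$ and $\mathbf G_2/\mathbf{SO}(4)$ and have a prescribed curved geometry at infinity. The geometries are those of second order ODEs, third order ODEs, and generic rank $2$ distributions in dimension $5$. Every small deformation of the flat geometry in which the distinguished curves stay closed is the conformal infinity of such a metric. For the first two spaces this gives an infinite-dimensional family of isometry classes. For $\mathbf G_2/\mathbf{SO}(4)$ we obtain such a family from distributions with Heisenberg symmetry.
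\end{abstract}
\maketitle

\section{Introduction}

Let $[g_0]$ be a conformal structure on a manifold. Away from a null hypersurface, a Ricci-flat ambient metric for $[g_0]$ is a cone over an Einstein metric
\[
g_+=x^{-2}(dx^2+g_x),
\]
called a \emph{Poincar\'e metric} with \emph{conformal infinity} $[g_0]$, see \cite{FG}. The model is hyperbolic space, with the round sphere at infinity. Graham and Lee \cite{GL} proved that every small deformation of the round conformal structure is the conformal infinity of a \emph{complete} Einstein metric. Biquard \cite{Biq} extended this to the other symmetric spaces of rank one.

A symmetric space $X=G/K$ of higher rank also carries a geometry at infinity. If $G$ is split, then in polar coordinates its metric is
\begin{equation}\label{polar}
\bar g=|dH|^2+\sum_{\alpha>0}\sinh^2\alpha(H)\,(\theta^\alpha)^2 .
\end{equation}
Here $H$ runs through a Weyl chamber, $\alpha$ through the positive roots, and the $\theta^\alpha$ form a co-frame on the flag manifold $B$ of $G$. The directions of slowest growth define foliations of $B$ by circles, one for each simple root. Biquard and Mazzeo \cite{BM1} proposed that deformations of the structure on $B$ should again give rise to Einstein metrics, and in \cite{BM2} they proved this for products of two spaces of rank one. To our knowledge, the problem has remained open for irreducible spaces of higher rank.

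There are three split simple Lie algebras of rank two. The corresponding geometries are those of the differential equations
\[
y''=F(x,y,y'),\qquad y'''=F(x,y,y',y''),\qquad z'=F(x,y,y',y'',z),
\]
the last of which defines a generic rank $2$ distribution in dimension $5$. Nurowski \cite{Nur} related all three to conformal structures of indefinite signature. For the distributions, Anderson, Leistner and Nurowski \cite{ALN} found large classes of explicit ambient metrics with holonomy equal to the split group $\mathbf G_2$. Ambient metrics, however, are indefinite and incomplete \cite{GW}.

The goal of this paper is to solve the problem of Biquard and Mazzeo for these three geometries, and thereby to attach \emph{complete Riemannian} Einstein metrics to them. We show the following:
\begin{enumerate}
\item Every small deformation of the geometry on $B$ that keeps the leaves of both foliations closed is the conformal infinity of a complete Einstein metric, whose curvature is everywhere close to that of $G/K$ (Theorem \ref{main}).
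\item This applies to every family of closed curves in $\RP^2$ close to the family of lines, and to every family of closed Legendrian curves in $\RP^3$ close to the family of Legendrian lines. The resulting metrics on $\R^5$ and $\R^6$ have infinitely many moduli (Theorem \ref{ode}).
\item It applies to generic rank $2$ distributions close to the flat one whose abnormal curves are closed (Theorem \ref{zoll}). A variant for distributions with Heisenberg symmetry gives complete Einstein metrics on $\R^8$ with infinitely many moduli (Theorem \ref{heis}).
\end{enumerate}
Here a set of complete metrics \emph{has infinitely many moduli} if there is no $d$ such that its elements are all isometric to members of countably many smooth $d$-parameter families of complete metrics. In particular, such a set contains uncountably many isometry classes that are not symmetric.

The constructions in \cite{GL,Biq,BM2} start from an approximate solution whose error decays at infinity. In rank two this is hard to arrange along the walls of the Weyl chamber. Our approach needs no decay. We show that on the three model spaces the linearised Einstein operator is invertible on \emph{bounded} tensors. It is then enough to find a complete metric that is everywhere \emph{locally} close to $G/K$, and such a metric can be written down explicitly.

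The gauge we use is that of \cite{GL,Biq}. The invertibility comes from Parthasarathy's Dirac inequality \cite{Par} and the familiar comparison of the bottom of the spectrum with the volume growth, as in \cite{Tay}. It is closely related to Bamler's theorem \cite{Bam} that these symmetric spaces are stable under the Ricci flow for small bounded perturbations. The non-symmetric metrics found here are not perturbations of $\bar g$ of that kind. Einstein deformations of a different origin are known in special cases. For $\mathbf{Sp}(4,\R)/\mathbf U(2)$ there are K\"ahler--Einstein metrics on deformed domains \cite{CY}. Einstein metrics with a large nilpotent symmetry group, as in Theorem \ref{heis}, have been obtained from Higgs bundles over closed surfaces \cite{LT}. Two questions that we leave open are stated in Remark \ref{open}.

\section{Almost symmetric metrics and Einstein metrics}

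\subsection{The model spaces}
Throughout, $\fg=\fk\oplus\fp$ is $\mathfrak{sl}(3,\R)$, $\mathfrak{sp}(4,\R)$ or the split form of $\fg_2$, and $G$ is its connected adjoint group. The space $X=G/K$ is diffeomorphic to $\R^n$ with $n=5,6,8$, respectively. The Killing form defines a metric $\bar g$ on $X$ with $Ric(\bar g)=-\frac12\bar g$.

Fix a maximal abelian $\fa\subset\fp$ and an open Weyl chamber $\fa^+$. The letters $\alpha,\beta,\gamma$ denote positive roots, and $\rho$ is half their sum. We number the simple roots so that the highest root is $\alpha_1+\alpha_2$, $\alpha_1+2\alpha_2$ or $3\alpha_1+2\alpha_2$. We write $w_j(\alpha)$ for the coefficient of $\alpha_j$ in $\alpha$, and $\gamma\le\delta$ if $w_j(\gamma)\le w_j(\delta)$ for $j=1,2$.

Choose unit vectors $X_\alpha\in\fk$ and $Y_\alpha\in\fp$ in $\fg_\alpha\oplus\fg_{-\alpha}$ with
\begin{equation}\label{Ad}
\Ad(e^{-H})X_\alpha=\cosh\alpha(H)\,X_\alpha-\sinh\alpha(H)\,Y_\alpha,\qquad H\in\fa .
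\end{equation}
The $X_\alpha$ form a left-invariant frame on $K$, with dual co-frame $\theta^\alpha$. We abbreviate $X_i=X_{\alpha_i}$. The centraliser $M$ of $\fa$ in $K$ is finite and acts on the $X_\alpha$ by signs. We identify objects on $B=K/M$ with their $M$-equivariant lifts to $K$.

Every point of $X$ is of the form $ke^HK$ with a unique $H\in\overline{\fa^+}$, so $\alpha_1$ and $\alpha_2$ are continuous functions on $X$. The set where both are positive is $B\times\fa^+$, and there $\bar g$ is given by \eqref{polar}.

\subsection{A vanishing theorem}
For a metric with Lichnerowicz Laplacian $\Delta_L$ we set $P=\Delta_L+1$, acting on symmetric $2$-tensors.

\begin{lemma}\label{gap}
On $(X,\bar g)$ we have $\int\langle Ph,h\rangle\ge(|\rho|^2+\frac14)\int|h|^2$ for all compactly supported $h$.
\end{lemma}
\begin{proof}
On $X$ we have $\Delta_L=-\mathcal C$, where $\mathcal C$ is the Casimir operator of $\fg$. Let $S$ be the spin module of $\fp$, let $\tau$ be an irreducible $\fk$-module, identified with its highest weight, and let $\rho_c$ be half the sum of the positive roots of $\fk$. By Parthasarathy's formula \cite{Par}, see also \cite[Ch.~II]{BW}, the square of the Dirac operator on the bundle associated with $S\otimes\tau$ is $-\mathcal C+|\tau+\rho_c|^2-|\rho|^2$. Hence, if $\mu\subset S\otimes\tau$, then on the bundle associated with $\mu$,
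\[
P\ \ge\ |\rho|^2+1-|\tau+\rho_c|^2 .
\]
It remains to find, for each irreducible $\mu\subset S^2\fp^{\mathbb C}$, such a $\tau$ with $|\tau+\rho_c|^2\le\frac34$.

For $\fk=\mathfrak{so}(3)$ we label modules by their spin. Then $\fp=2$, $S=\frac32$ and $|\tau+\rho_c|^2=(\tau+\frac12)^2/12$. For $\mu=4,2,0$ we take $\tau=\frac52,\frac12,\frac32$, with values $\frac9{12},\frac1{12},\frac4{12}$.

For $\fk=\mathfrak u(2)$ we have $\fp^{\mathbb C}=(2,0)\oplus(0,-2)$ and
\[
S=(\tfrac32,\tfrac32)\oplus(\tfrac32,-\tfrac12)\oplus(\tfrac12,-\tfrac32)\oplus(-\tfrac32,-\tfrac32).
\]
For $\tau=(a,b)$ the value is $((a+\frac12)^2+(b-\frac12)^2)/12$. Up to duality, the choices are
\[
\begin{array}{c|ccccc}
\mu&(4,0)&(2,2)&(2,-2)&(1,-1)&(0,0)\\ \hline
\tau&(\frac52,\frac12)&(\frac12,\frac12)&(\frac12,-\frac32)&(-\frac12,-\frac12)&(\frac32,\frac32)\\[1mm]
12\,|\tau+\rho_c|^2&9&1&5&1&5
\end{array}
\]

For $\fk=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$ let $(a,b)=S^a\mathbb C^2\otimes S^b\mathbb C^2$. Then $\fp=(1,3)$ and $S=(2,0)\oplus(1,3)\oplus(0,4)$. For $\tau=(a,b)$ the value is $(3(a+1)^2+(b+1)^2)/48$. The choices are
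\[
\begin{array}{c|cccc}
\mu&(2,6)&(2,2)&(0,4)&(0,0)\\ \hline
\tau&(1,3)&(0,2)&(0,0)&(2,0)\\
48\,|\tau+\rho_c|^2&28&12&4&28
\end{array}
\]
In each case the normalisation of the norm is fixed by the fact that the Casimir operator of $\fk$ acts on $\fp$ by $\frac12$.
\end{proof}

\begin{proposition}\label{liouville}
If $h$ is a bounded solution of $(P+t)h=0$ on $(X,\bar g)$ with $t\ge0$, then $h=0$.
\end{proposition}
\begin{proof}
Choose $a>0$ with $|\rho|^2<a^2<|\rho|^2+\frac14$. By \eqref{polar} the volume density is at most $e^{2|\rho||H|}$, so $f=e^{-a|H|}$ is square integrable. For compactly supported Lipschitz functions $u$ we have
\[
\int\langle(P+t)(uh),uh\rangle=\int|du|^2|h|^2 .
\]
We let $u$ tend to $f$ through cut-offs. Since $|df|=af$, Lemma \ref{gap} gives $(|\rho|^2+\frac14)\int|fh|^2\le a^2\int|fh|^2$. Hence $h=0$.
\end{proof}

\subsection{Perturbation to an Einstein metric}
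Let $\bar R$ be the curvature tensor of $\bar g$. We call a metric with curvature tensor $R$ \emph{$\eps$-symmetric} if at every point
\begin{itemize}
\item $|R-\bar R|\le\eps$ for some isometric identification of the tangent space with $\fp$, and
\item $|\nabla^jR|\le\eps$ for $1\le j\le10$.
\end{itemize}
We use the following standard consequence of the Jacobi equation. Suppose that the metrics $g_m$ are complete and $\eps_m$-symmetric on balls $B(x_m,r_m)$, with $\eps_m\to0$ and $r_m\to\infty$. Then their pull-backs by the exponential maps at $x_m$, in suitable frames, converge to $\bar g$ in $C^8_{loc}$. We denote by $\|\cdot\|_j$ the supremum over all points of the $C^{j,1/2}$-norm in the exponential chart of radius one.

For a metric $g^0$ let $b_{g^0}=\delta_{g^0}+\frac12d\,\mathrm{tr}_{g^0}$ be its Bianchi operator, and let
\[
\Phi(g)=Ric(g)+\tfrac12g+\delta_g^*\,b_{g^0}(g).
\]
The linearisation of $\Phi$ at $g^0$ is $\frac12P$, where $P$ is formed with $g^0$.

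\begin{theorem}\label{perturb}
There are $\eps_0,\delta,C>0$ with the following property. If $g^0$ is a smooth, complete, $\eps$-symmetric metric with $\eps\le\eps_0$, then there is exactly one $h$ with $\|h\|_4\le\delta$ and $\Phi(g^0+h)=0$. It satisfies $\|h\|_4\le C\eps$, and $g=g^0+h$ is a smooth complete metric with $Ric(g)=-\frac12g$.
\end{theorem}
\begin{proof}
Since the curvature is bounded, there is a universal $T$ for which the maximum principle gives $\sup|h|\le\sup|(P+T)h|$. Solving Dirichlet problems on an exhaustion and using Schauder estimates, we see that $P+T\colon C^{4,1/2}\to C^{2,1/2}$ is invertible.

We claim that for small $\eps_0$ there is a uniform estimate
\begin{equation}\label{apriori}
\|h\|_4\le C\,\|(P+t)h\|_2,\qquad 0\le t\le T.
\end{equation}
By the Schauder estimates it suffices to bound $\sup|h|$. If this were impossible, there would be $\eps_m$-symmetric metrics with $\eps_m\to0$, numbers $t_m\in[0,T]$, tensors $h_m$ and points $x_m$ with
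\[
\sup|h_m|=1,\qquad|h_m(x_m)|\ge\tfrac12,\qquad\|(P+t_m)h_m\|_2\to0 .
\]
Pull back by the exponential maps at $x_m$. A subsequence converges to a non-zero bounded solution of $(P+t)h=0$ on $X$, which contradicts Proposition \ref{liouville}.

By \eqref{apriori} and the method of continuity, $P$ has a uniformly bounded inverse. Moreover $\|\Phi(g^0)\|_2\le C\eps$, and the nonlinear part of $\Phi$ obeys uniform quadratic estimates. The contraction principle gives $h$, and $h$ is smooth by elliptic regularity.

Finally let $W=b_{g^0}(g)$. Applying $b_g$ to $\Phi(g)=0$ gives $\nabla^*\nabla W-Ric(g)W=0$. The metric $g$ is complete with bounded curvature, $Ric(g)\le-\frac14g$, and $W$ is bounded. The Omori--Yau maximum principle gives $W=0$, so $g$ is Einstein.
\end{proof}

\section{Boundary structures and their Einstein metrics}

\subsection{Admissible deformations}\label{adm}
The line fields $E_i=\R X_i$ on $B$ are tangent to two fibrations by circles. Let $\varphi$ be a smooth diffeomorphism of $B$ that is $\eps$-close to the identity in $C^{20}$. We set
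\[
\hat X_1=X_1,\qquad\hat X_2=\varphi_*X_2,\qquad\hat E_i=\R\hat X_i .
\]
Up to a diffeomorphism, every pair of fibrations close to the standard pair arises in this way.

For each non-simple root $\gamma$ fix an $i$ such that $\gamma-\alpha_i$ is a positive root. Then $[X_i,X_{\gamma-\alpha_i}]=cX_\gamma+c'X_{\gamma-2\alpha_i}$ with $c\neq0$, where the last term is absent unless $\gamma-2\alpha_i$ is a positive root. With the same constants we define recursively
\begin{equation}\label{frame}
\hat X_\gamma=c^{-1}\big([\hat X_i,\hat X_{\gamma-\alpha_i}]-c'\hat X_{\gamma-2\alpha_i}\big).
\end{equation}
This is a frame, and we denote its dual by $\hat\theta^\alpha$. We write $O(\eps)$ for quantities that are bounded by $C\eps$ together with their derivatives up to order $12$ along the frame in use. Thus $\hat X_\alpha-X_\alpha=O(\eps)$.

We call the deformation \emph{admissible} if
\begin{equation}\label{admissible}
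[\hat X_\alpha,\hat X_\beta]\in\Span\{\hat X_\gamma\mid\gamma\le\alpha+\beta\}\qquad\text{for all }\alpha,\beta .
\end{equation}
Equivalently, the distributions $\hat F_j^m=\Span\{\hat X_\gamma\mid w_j(\gamma)\le m\}$ satisfy $[\hat F_j^m,\hat F_j^l]\subset\hat F_j^{m+l}$ for $j=1,2$. The standard frame has this property. In Sections \ref{secode} and \ref{secg2} we will see that \eqref{admissible} holds for each of the three geometries. Let $c_{\alpha\beta}^\gamma$ and $\hat c_{\alpha\beta}^\gamma$ be the structure functions of the two frames.

\begin{lemma}\label{constants}
For an admissible deformation, $\hat c_{\alpha\beta}^\gamma-c_{\alpha\beta}^\gamma$ is $O(\eps)$, and it vanishes unless $\gamma\le\alpha+\beta$ and $\gamma\ne\alpha+\beta$.
\end{lemma}
\begin{proof}
Only the case $\gamma=\alpha+\beta$ needs an argument. By \eqref{admissible}, the numbers $\hat c_{\alpha\beta}^{\alpha+\beta}$ at any point define a Lie algebra graded by the positive roots. It is generated by the classes of $\hat X_1$ and $\hat X_2$. These satisfy the Serre relations, because the degrees of those relations are not roots. By comparing dimensions we see that this algebra is $\bigoplus_{\alpha>0}\fg_\alpha$. The recursion \eqref{frame} expresses its basis through the generators in the same way for both frames, so the constants agree.
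\end{proof}

On $B\times\fa^+$ we define
\begin{equation}\label{ansatz}
\hat g=|dH|^2+\sum_{\alpha}s_\alpha^2\,(\hat\theta^\alpha)^2,\qquad s_\alpha=\sinh\alpha(H).
\end{equation}
We say that a metric $g$ has \emph{conformal infinity} $(\hat E_1,\hat E_2)$ if an open set can be identified with $B\times\{\alpha_1,\alpha_2>10\}$ in such a way that $g$ is uniformly equivalent to $\hat g$ and $|g-\hat g|_{\hat g}\to0$ as $\min(\alpha_1,\alpha_2)\to\infty$. Then $\hat E_i$ consists of the vectors tangent to $B$ whose length grows no faster than $e^{\alpha_i}$.

\subsection{An ansatz for the Einstein metric}
The metric \eqref{ansatz} is singular along the walls, where we have to modify it. All curvature estimates will come from the following observation.

\begin{lemma}\label{cartan}
Let $\omega=\omega_\fk+\omega_\fp$ be an equivariant $\fg$-valued $1$-form on a principal bundle over an $n$-manifold, with structure group contained in $K$. Assume that $\omega$ reproduces the generators of the action, and let $\Omega=d\omega+\frac12[\omega,\omega]$. Suppose that there is a frame $V_a$ on the total space such that
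\begin{enumerate}
\item the functions $\omega(V_a)$ are bounded with their derivatives up to order $12$,
\item $\omega_\fp$ has a bounded right inverse with respect to this frame, and
\item $\Omega(V_a,V_b)=O(\eps)$.
\end{enumerate}
Then $|\omega_\fp|^2$ descends to a $C\eps$-symmetric metric.
\end{lemma}
\begin{proof}
The form $\omega_\fk$ defines a metric connection $\nabla'$ with torsion $\Omega_\fp$ and curvature $\bar R+\Omega_\fk$, and $\bar R$ is $\nabla'$-parallel. By assumption, $\Omega$ and its first $11$ covariant derivatives have norm at most $C\eps$. The Levi-Civita connection differs from $\nabla'$ by a linear expression in $\Omega_\fp$.
\end{proof}

\begin{proposition}\label{approx}
For an admissible deformation there are a complete $C\eps$-symmetric metric $g^0$ on $X$ and a diffeomorphism $\Psi$ of $B\times\fa^+$ preserving $H$ such that $g^0=\Psi^*\hat g$ on $\{\alpha_1,\alpha_2>10\}$. Both depend smoothly on any parameters in $\varphi$. For $\varphi=\mathrm{id}$ they are $\bar g$ and the identity.
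\end{proposition}
\begin{proof}
We cover $X$ by the open sets
\begin{gather*}
U_0=\{\alpha_1,\alpha_2<10\},\qquad U_c=\{\alpha_1,\alpha_2>1\},\\
U_i=\{\alpha_i<3,\ \alpha_j>5\},\qquad\{i,j\}=\{1,2\}.
\end{gather*}

\emph{The interior of the chamber.} On $K\times\{\alpha_1,\alpha_2>1\}$ let
\[
\omega=\Ad(e^{-H})\textstyle\sum_\alpha\hat\theta^\alpha X_\alpha+dH .
\]
By \eqref{Ad} we have $|\omega_\fp|^2=\hat g$. We use the frame that consists of $V_\alpha=e^{-\alpha(H)}\hat X_\alpha$ and the coordinate fields of $\fa$. The only non-zero components of $\Omega$ are
\begin{equation}\label{Omega}
\Omega(V_\alpha,V_\beta)=-\sum_\gamma(\hat c_{\alpha\beta}^\gamma-c_{\alpha\beta}^\gamma)\,e^{-(\alpha+\beta)(H)}\,\Ad(e^{-H})X_\gamma .
\end{equation}
By Lemma \ref{constants} they are $O(\eps e^{-\min(\alpha_1,\alpha_2)})$. Lemma \ref{cartan} shows that $\hat g$ is $C\eps$-symmetric on $U_c$, with an error that tends to zero as $\min(\alpha_1,\alpha_2)\to\infty$.

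\emph{The walls.} Let $\varphi_1=\mathrm{id}$ and $\varphi_2=\varphi$. Fix $i$ and pull back the deformed frame by $\varphi_i$. This gives a frame $\tilde X_\alpha$ with $\tilde X_i=X_i$, and distributions $\tilde F^m=\varphi_i^*\hat F_j^m$. Let $M_i=M\exp(\R X_i)$. Since $[X_i,\tilde F^m]\subset\tilde F^m$, these distributions are invariant under the right action of $M_i$ on $K$.

Let $X'_\alpha$ be the orthogonal projection of $X_\alpha$ to $\tilde F^{w_j(\alpha)}$, with respect to the bi-invariant metric of $K$. Define a $\fk$-valued $1$-form $\theta'$ by $\theta'(X'_\alpha)=X_\alpha$. The group $M_i$ preserves the span of the $X_\alpha$ with a given value of $w_j$. Therefore $\theta'$ is $M_i$-equivariant, and $\theta'(X_i)=X_i$. The form $\Theta'=d\theta'+\frac12[\theta',\theta']$ is $O(\eps)$, and
\begin{equation}\label{Theta}
\Theta'(X'_\alpha,X'_\beta)\in\Span\{X_\gamma\mid w_j(\gamma)\le w_j(\alpha)+w_j(\beta)\}.
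\end{equation}

Let $\fq=\fa\oplus\R Y_{\alpha_i}$. The map $(k,y)\mapsto ke^yK$ makes an open subset of $K\times\fq$ into a principal $M_i$-bundle over $U_i$. On it we put
\[
\omega=\Ad(e^{-y})\theta'+e^{-y}de^y,\qquad\text{so that}\quad\Omega=\Ad(e^{-y})\Theta'.
\]
Write $y=y_0+rH_j$, where $H_j\in\fa$ satisfies $\alpha_i(H_j)=0$ and $\alpha_j(H_j)=1$, and $y_0\perp H_j$. Over $U_i$ the vector $y_0$ is bounded and $r$ is positive. We use the frame that consists of $V_\alpha=e^{-w_j(\alpha)r}X'_\alpha$ and the coordinate fields of $\fq$.

We have $|\Ad(e^{-y})X_\gamma|\le Ce^{w_j(\gamma)r}$, and likewise for the derivatives in $y$. This gives condition (i) of Lemma \ref{cartan}, and with \eqref{Theta} it gives (iii). By equivariance it suffices to check (ii) at $y=H\in\overline{\fa^+}$. There it follows from \eqref{Ad}, because $e^{-w_j(\alpha)r}s_\alpha$ is bounded below for $\alpha\neq\alpha_i$, and the directions in $\fq$ account for $\fa\oplus\R Y_{\alpha_i}$. We obtain a smooth $C\eps$-symmetric metric $g_i$ on $U_i$. Off the wall it is given by \eqref{ansatz} with the frame $X'_\alpha$ in place of $\hat X_\alpha$.

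\emph{Gluing.} Write $\varphi=\exp v$ for a small vector field $v$ on $B$, using the Riemannian exponential map. Fix a smooth function $\chi\colon\fa^+\to[0,1]$ that is $0$ on $U_1$ and $1$ on $U_2$, and let
\[
\Psi(b,H)=\big(\exp_b(\chi(H)v),H\big).
\]
On $U_i\cap U_c$ the metric $\Psi^*\hat g$ is given by \eqref{ansatz} with the frame $\tilde X_\alpha$. Now $\tilde X_\alpha-X'_\alpha$ is a combination, with coefficients $O(\eps)$, of those $X'_\beta$ with $w_j(\beta)\le w_j(\alpha)$. For these, $s_\beta/s_\alpha$ is bounded, because $1<\alpha_i<3$. Hence $\Psi^*\hat g-g_i=O(\eps)$ in an orthonormal frame. On the relatively compact set $U_0$, the metrics $\Psi^*\hat g$ and $g_i$ differ from $\bar g$ by $O(\eps)$ wherever they are defined.

Take a partition of unity subordinate to the cover which, outside a compact set, depends only on $\alpha_i$ on $U_i$. Its derivatives are bounded. The corresponding convex combination $g^0$ of $\bar g$, $g_1$, $g_2$ and $\Psi^*\hat g$ is therefore $C\eps$-symmetric. The proper function $|H|$ is $1$-Lipschitz for each of the four metrics and hence for $g^0$. So $g^0$ is complete.
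\end{proof}

\begin{theorem}\label{main}
If $\eps$ is sufficiently small, then every admissible deformation $(\hat E_1,\hat E_2)$ is the conformal infinity of a smooth complete Riemannian metric $g$ on $X\simeq\R^n$ with
\[
Ric(g)=-\tfrac12g .
\]
At every point the curvature tensor of $g$ is within $C\eps$ of that of $G/K$.
\end{theorem}
\begin{proof}
Applying Theorem \ref{perturb} to the metric of Proposition \ref{approx}, we obtain an Einstein metric $g=g^0+h$ with $\|h\|_4\le C\eps$. Let $x_m$ be points with $\min(\alpha_1,\alpha_2)(x_m)\to\infty$. By \eqref{Omega}, the pull-backs of $g^0$ by the exponential maps at $x_m$ converge to $\bar g$. Every subsequential limit of the pull-backs of $h$ is a small solution of $\Phi(\bar g+h)=0$ on $X$. It vanishes by the uniqueness in Theorem \ref{perturb}. Hence $|h|(x_m)\to0$.
\end{proof}

\subsection{On the isometry classes of the Einstein metrics}
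Now consider a smooth family $\varphi_s$ of admissible deformations, with $s$ near $0\in\R^N$ and $\varphi_0=\mathrm{id}$. Let $g_s=g^0_s+h_s$ be the resulting Einstein metrics. For $\sigma\in\R^N$, a dot denotes the derivative at $s=0$ in the direction $\sigma$, and we write $\dot X_\alpha$ for that of $\hat X_\alpha$. We call $\sigma$ \emph{trivial} if there is a continuous vector field $\eta$ on $B$ such that, in the sense of distributions,
\begin{equation}\label{trivial}
\dot X_i\equiv[\eta,X_i]\mod X_i,\qquad i=1,2 .
\end{equation}

\begin{proposition}\label{moduli}
Suppose that no $\sigma\neq0$ is trivial and that $d+\frac12n(n+1)<N$. Then the $g_s$ are not all isometric to members of countably many smooth $d$-parameter families of complete metrics.
\end{proposition}
\begin{proof}
\emph{Step 1: dependence on $s$.} We have $\|h_s\|_4\le C|s|$. Compactness and the uniqueness in Theorem \ref{perturb} show that $s\mapsto g_s$ is continuous in $C^4_{loc}$. If $s\to0$ and $s/|s|\to\sigma$, then every subsequential limit $\dot h$ of $h_s/|s|$ is bounded in $C^4$ with respect to $\bar g$, and it solves
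\[
\tfrac12P\dot h=-\big(Ric(g^0_s)+\tfrac12g^0_s\big)^{\textstyle\cdot}.
\]
By Proposition \ref{liouville} this equation determines $\dot h$, linearly in $\sigma$. Hence $g_s=\bar g+\Lambda(s)+o(|s|)$ in $C^4_{loc}$, with the linear map $\Lambda(\sigma)=\dot g^0+\dot h$.

\emph{Step 2: if $\Lambda(\sigma)$ is a Lie derivative of $\bar g$, then $\sigma$ is trivial.} On $\{\alpha_1,\alpha_2>10\}$ the tensor $\dot g^0$ differs from the derivative $\dot{\hat g}$ of \eqref{ansatz} by a Lie derivative of $\bar g$. So there we have $\cL_\xi\bar g=\dot{\hat g}+\dot h$ for some vector field $\xi$. Write $\xi=\sum a_k\partial_k+\eta$, where the $\partial_k$ are orthonormal coordinate fields on $\fa$ and $\eta=\eta(H)$ is tangent to $B$. The components of this equation include, for $\alpha\neq\beta$,
\begin{align}
\partial_ka_l+\partial_la_k&=\dot h(\partial_k,\partial_l),\label{e1}\\
X_\alpha a_k+s_\alpha^2\,\theta^\alpha(\partial_k\eta)&=\dot h(\partial_k,X_\alpha),\label{e2}\\
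s_\beta^2\,\theta^\beta(\dot X_\alpha-[\eta,X_\alpha])+s_\alpha^2\,\theta^\alpha(\dot X_\beta-[\eta,X_\beta])&=\dot h(X_\alpha,X_\beta).\label{e3}
\end{align}
Fix $H_0$ in this region and let $H\in H_0+\fa^+$. Equation \eqref{e1} expresses each $\partial_k\partial_la_m$ through first derivatives of the functions $\dot h(\partial_k,\partial_l)$. As $\dot h$ is bounded in $C^2$, we get $|\partial_k\partial_lX_\alpha a_m|\le Cs_\alpha$. Integrating along the segment from $H_0$ to $H$ gives $|X_\alpha a_m|\le C|H|^2s_\alpha$. Then \eqref{e2} gives
\[
|\theta^\alpha(\partial_k\eta)|\le C|H|^2s_\alpha^{-1}.
\]
Thus $\partial_k\eta$ decays exponentially in every closed subcone of $\fa^+$. Along each ray $H_0+t\tau$ with $\tau\in\fa^+$, the fields $\eta(H)$ therefore converge uniformly to a continuous vector field $\eta_\infty$ on $B$, which does not depend on $\tau$.

Given $i$, choose $\tau$ with $\alpha_j(\tau)>\alpha_i(\tau)$. Along this ray $s_{\alpha_i}/s_\beta\to0$ for every $\beta\ne\alpha_i$. Put $\alpha=\alpha_i$ in \eqref{e3} and divide by $s_\beta^2$. The right hand side tends to zero, since $|\dot h(X_\alpha,X_\beta)|\le Cs_\alpha s_\beta$. The second term on the left tends to zero as a distribution, since $[\eta,X_\beta]$ converges as a distribution. Hence $\theta^\beta(\dot X_i-[\eta_\infty,X_i])=0$ for all $\beta\neq\alpha_i$, which is \eqref{trivial}.

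\emph{Step 3: counting parameters.} Fix a point of $X$ and a $\bar g$-orthonormal frame there, and orthonormalise the frame for $g_s$. Let $J(s)$ be the pull-back of $g_s$ to $\R^n$ by the resulting exponential map. By Step 1, $J$ is continuous, and it is differentiable at $0$, with values in $C^0_{loc}$. The exponential map of $\bar g$ is a diffeomorphism, and under it $dJ(\sigma)$ is the sum of $\Lambda(\sigma)$ and a Lie derivative of $\bar g$. By Step 2, $dJ$ is injective.

Evaluating suitable components of $J(s)$ at finitely many points, we obtain a continuous map to $\R^N$ with invertible derivative at $0$. By degree theory its image has non-empty interior. For a smooth $d$-parameter family of complete metrics, the same evaluations, taken at all orthonormal frames, define a smooth map from a manifold of dimension $d+\frac12n(n+1)<N$. Countably many such maps cover only a set of measure zero.
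\end{proof}

There is a simple test for non-triviality. Let $Z=B/E_1$ and fix $z\in Z$. The leaves of $E_2$ project to curves in $Z$. The $2$-jets at $z$ of those that pass through $z$ form an immersed circle $\Sigma$ in the space of $2$-jets of unparametrised curves. Any infinitesimal variation $\dot X_2$ of $E_2$ induces a normal variation $\nu$ of $\Sigma$. It depends linearly and continuously on $\dot X_2$.

\begin{lemma}\label{test}
There is a fixed finite-dimensional space that contains $\nu$ whenever $\sigma$ is trivial.
\end{lemma}
\begin{proof}
Suppose first that $\eta$ in \eqref{trivial} is smooth. Since $\dot X_1=0$, it projects to a vector field on $Z$, and the curves are moved infinitesimally by this field. So $\nu$ depends linearly on its $2$-jet at $z$, and lies in a fixed finite-dimensional space.

In general, average \eqref{trivial} over left translations with a smooth approximate identity. This preserves the $X_i$, makes $\eta$ smooth, and changes $\dot X_2$ arbitrarily little in $C^\infty$. The claim follows because finite-dimensional subspaces are closed.
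\end{proof}

Consequently, the Einstein metrics have infinitely many moduli as soon as there are admissible families, with any number of parameters, whose variations $\nu$ span spaces of arbitrarily large dimension. Indeed, we can restrict the parameters to a subspace that is mapped by $\nu$ injectively and transversally to the space in Lemma \ref{test}, and apply Proposition \ref{moduli}.

\section{Second and third order ODEs and their Einstein metrics}\label{secode}

For $\fg=\mathfrak{sl}(3,\R)$ we have $Z=\RP^2$, and the leaves of $E_2$ project to the lines. For $\fg=\mathfrak{sp}(4,\R)$ we have $Z=\RP^3$ with its standard contact structure, and they project to the Legendrian lines.

Let $\pi\colon B\to Z$ be the projection. By a \emph{nearby family of closed curves} we mean a smooth map $\hat\pi\colon B\to Z$ that is $C^{20}$-close to $\pi$. Its curves are the images of the leaves of $E_2$. Locally, a nearby family in $\RP^2$ consists of the solutions of an equation $y''=F(x,y,y')$. A nearby family of Legendrian curves in $\RP^3$ consists locally of the prolonged solutions of an equation $y'''=F(x,y,y',y'')$.

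We can write $\hat\pi=\pi\circ\varphi$, where $\varphi(b)$ is the point of $\pi^{-1}(\hat\pi(b))$ nearest to $b$. The curves are then the projections of the leaves of $\hat E_2=\varphi_*E_2$.

\begin{theorem}\label{ode}
\begin{enumerate}
\item Every family of closed curves in $\RP^2$ that is sufficiently close to the family of lines is the conformal infinity of a complete Einstein metric on $\R^5$, modelled on $\mathbf{SL}(3,\R)/\mathbf{SO}(3)$.
\item Every family of closed Legendrian curves in $\RP^3$ that is sufficiently close to the family of Legendrian lines is the conformal infinity of a complete Einstein metric on $\R^6$, modelled on $\mathbf{Sp}(4,\R)/\mathbf U(2)$.
\end{enumerate}
In both cases these metrics have infinitely many moduli.
\end{theorem}
\begin{proof}
In case (i), the sum of any two distinct positive roots is at least the highest root, so \eqref{admissible} is automatic.

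In case (ii), the only condition in \eqref{admissible} that is not automatic is that $[\hat X_1,\hat X_{\alpha_1+\alpha_2}]$ lies in the span of $\hat X_1$, $\hat X_2$ and $\hat X_{\alpha_1+\alpha_2}$. The preimage in $B$ of the contact distribution is a rank $3$ distribution that is invariant under $X_1$. It contains $\hat X_1$, and it contains $\hat X_2$ because the curves are Legendrian. So it equals this span, and the condition holds. In both cases Theorem \ref{main} applies.

To find moduli, fix a line $\ell_0$ through $z$. Use coordinates $(x,y)$, or contact coordinates $(x,y,p)$, centred at $z$, in which $\ell_0$ is a graph over $x$. Let $v$ be a vector field on $Z$ that equals $x^2\partial_y$ near $z$ in case (i). In case (ii) let $v$ be a contact vector field that equals $x^3\partial_y+3x^2\partial_p$ near $z$.

Let $f_1,\dots,f_N$ be functions on the space of lines $B/E_2$, supported near $\ell_0$. Move each line $\ell$ by the flow of $v$ for the time $\sum s_kf_k(\ell)$. This gives a smooth family of admissible deformations. For a line through $z$, it changes only the derivative $y''$ at $z$ in case (i), and only $y'''$ in case (ii). Hence $\nu$ is the restriction of $\sum\sigma_kf_k$ to $\Sigma$ times a non-vanishing normal field. These variations span spaces of arbitrarily large dimension.
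\end{proof}

\section{Generic 2-distributions in dimension 5 and their Einstein metrics}\label{secg2}

\subsection{Distributions with closed abnormal curves}
Let $\cD$ be a generic rank $2$ distribution on a $5$-manifold $Q$. The manifold $\mathbb P(\cD)$ carries the vertical line field $\hat E_2$. It also carries the hyperplane field $\mathcal H$ whose value at a line $\ell\subset\cD_x$ is the preimage of $[\cD,\cD]+[\ell,[\cD,\cD]]$. The Cauchy characteristic of $\mathcal H$ is a line field $\hat E_1$ that projects to $\ell$. Its leaves are the \emph{abnormal curves} of $\cD$, see \cite{BH,Zel}.

For $\fg=\fg_2$, the manifold $Q=B/E_2$ carries the flat distribution $\cD_0$. We have $B=\mathbb P(\cD_0)$, and these line fields are $E_1$ and $E_2$. For $\cD$ near $\cD_0$ we identify $\mathbb P(\cD)$ with $B$ by orthogonal projection.

\begin{theorem}\label{zoll}
Let $\cD$ be a distribution on $Q$ close to $\cD_0$. Suppose that its abnormal curves form a fibration of $B$ that is the image of the standard one under a diffeomorphism sufficiently $C^{20}$-close to the identity. Then $\cD$ is the conformal infinity of a complete Einstein metric on $\R^8$, modelled on $\mathbf G_2/\mathbf{SO}(4)$.
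\end{theorem}
\begin{proof}
After pulling back by this diffeomorphism we are in the setting of Section \ref{adm}. Let $F_1^0,\dots,F_1^3$ be the preimages of $0$, $\cD$, $[\cD,\cD]$ and $TQ$. Let $F_2^0=\hat E_1$, $F_2^1=\mathcal H$ and $F_2^2=TB$. Both filtrations satisfy $[F_j^m,F_j^l]\subset F_j^{m+l}$, and $\hat X_i\in F_j^{w_j(\alpha_i)}$. By \eqref{frame} we get $\hat X_\gamma\in F_j^{w_j(\gamma)}$ for all $\gamma$.

The ranks are $1,3,4,6$ and $1,5,6$. These are the numbers of roots with $w_j\le m$, so $F_j^m=\hat F_j^m$. The deformation is admissible, and Theorem \ref{main} applies.
\end{proof}

\subsection{Distributions with Heisenberg symmetry}
Let $\fn_k$ be the sum of the spaces $\fg_{-\alpha}$ with $w_2(\alpha)=k$, for $k=1,2$. Then $\fn_1\oplus\fn_2$ is the Lie algebra of a $5$-dimensional Heisenberg group $\mathbf H\subset\mathbf G_2$. The bracket is a symplectic form on $\fn_1\simeq\R^4$, so $\mathbb P(\fn_1)$ is the contact manifold $\RP^3$.

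We now replace $K$ by $\Gamma=\mathbf H\rtimes M_1$, where $M_1=M\exp(\R X_1)$, and $B$ by $\Gamma/M$. For $\alpha\ne\alpha_1$ we replace $X_\alpha$ by $X_\alpha-Y_\alpha\in\fg_{-\alpha}$, and $s_\alpha$ by $e^{\alpha(H)}$. Every point of $X$ is of the form $ke^HK$ with $k\in\Gamma$ and $\alpha_1(H)\ge0$. In these horospherical coordinates, $\bar g=|dH|^2+\sum s_\alpha^2(\theta^\alpha)^2$.

On $\Gamma=\mathbf H\times M_1$, the field $X_1$ differentiates along $t\in M_1$. The field $X_2$ is the left-invariant field on $\mathbf H$ given by $u_0(t)=\Ad(t)X_2\in\fn_1$. The curve $[u_0]\subset\mathbb P(\fn_1)$ is a Legendrian twisted cubic.

Let $[u]$ be a closed Legendrian curve that is $\eps$-close to $[u_0]$ in $C^{20}$. Represent it by a map $u\colon M_1\to\fn_1$ close to $u_0$ and with the same $M$-equivariance. We put $\hat X_1=X_1$ and $\hat X_2=u(t)$, and define the remaining $\hat X_\gamma$ by \eqref{frame}.

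Then $\hat X_{k\alpha_1+\alpha_2}$ is a combination of $u,u',\dots,u^{(k)}$, and $\hat X_{3\alpha_1+2\alpha_2}$ takes values in $\fn_2$. The Legendrian condition $[u,u']=0$ implies $[u,u'']=0$, and these two equations give \eqref{admissible}. Hence $\hat F_1^1$ descends to a generic rank $2$ distribution $\cD_u$ on the $5$-manifold $B/\hat E_2$. It is $\mathbf H$-invariant, and the leaves of $E_1$ are closed abnormal curves. The classical examples of distributions with such a symmetry are the Monge equations $z'=F(y'')$.

\begin{theorem}\label{heis}
For every closed Legendrian curve $[u]$ sufficiently close to the twisted cubic, $\cD_u$ is the conformal infinity of a complete, $\mathbf H$-invariant Einstein metric on $\R^8$, modelled on $\mathbf G_2/\mathbf{SO}(4)$. These metrics have infinitely many moduli.
\end{theorem}
\begin{proof}
Lemma \ref{constants} holds as before. In addition, the $\hat c_{\alpha\beta}^\gamma$ depend only on $t$, and they vanish unless $w_2(\gamma)=w_2(\alpha)+w_2(\beta)$. So the exponents in \eqref{Omega} involve only $\alpha_1$. The metric $\hat g$ in \eqref{ansatz} is therefore $C\eps$-symmetric on all of $\{\alpha_1>1\}$, whatever the sign of $\alpha_2$, and the error tends to zero as $\alpha_1\to\infty$.

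Next, $\hat X_\alpha-X_\alpha$ involves only those $X_\beta$ with $w_2(\beta)=w_2(\alpha)$. Hence $\hat g-\bar g=O(\eps)$ on $\{1<\alpha_1<3\}$. Interpolating there with a function of $\alpha_1$, we get a $C\eps$-symmetric metric $g^0$ that equals $\bar g$ near the wall. It is complete, because $H$ is $1$-Lipschitz and $g^0$ is uniformly equivalent to $\bar g$ wherever $H$ is bounded.

The proof of Theorem \ref{main} now gives the Einstein metric. It is $\mathbf H$-invariant because $g^0$ is, by the uniqueness in Theorem \ref{perturb}.

The proofs of Proposition \ref{moduli} and Lemma \ref{test} remain valid with $\Gamma$ in place of $K$, with estimates that are locally uniform on $B$. Here $Z=\mathbf H$, and the tangent directions of the curves through the identity form the curve $[u]$. So $\nu$ determines the normal variation of $[u]$. Flows of contact vector fields on $\mathbb P(\fn_1)$ give families of closed Legendrian curves whose normal variations span spaces of arbitrarily large dimension.
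\end{proof}

\begin{remark}\label{open}
We end with two questions that are not settled here. First, we do not know whether there are non-flat distributions on the compact manifold $Q$ that satisfy the hypothesis of Theorem \ref{zoll}. For this reason the moduli in the $\mathbf G_2$ case are obtained from Theorem \ref{heis}. Second, Proposition \ref{moduli} shows that the Einstein metric detects its conformal infinity to first order at the symmetric metric. We have not proved that the isometry class of the metric always determines the boundary structure.
\end{remark}

\end{document}
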